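\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\I}{\mathcal I}
\newcommand{\Q}{\mathcal Q}
\newcommand{\HH}{\mathcal H}
\newcommand{\dt}{\partial_t}
\newcommand{\eps}{\varepsilon}
\newcommand{\ld}{\lambda}
\newcommand{\les}{\lesssim}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Hyperbolic sine-Gordon dynamics below $4\pi$]
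{Dynamics for the hyperbolic sine-Gordon model below $4\pi$, with and without damping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the renormalized sine-Gordon wave equation with parameter $\beta$ on the two-dimensional torus. When it is forced by a space-time white noise and is not damped, its temperature grows linearly in time. We construct the solution with zero initial data on the whole interval $[0,8\pi/\beta^2)$, at the end of which the Gaussian chaos in the nonlinearity ceases to exist. The same proof gives global invariant Gibbs dynamics, damped or deterministic, for every $\beta^2<4\pi$; the known range for the damped model ended below $2.1\pi$. The proof uses a time-dependent family of Gibbs-type measures in place of an invariant measure, and restarts the Gaussian analysis on time scales that depend on the frequency.
\end{abstract}

\maketitle
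\tableofcontents

\section{Introduction}

\subsection{Main result}

This paper shows that an explicit time-dependent family of measures can be used to solve a singular wave equation in a range of parameters where the known local theory does not apply. We consider the hyperbolic sine-Gordon equation on $\T^2=(\R/2\pi\Z)^2$:
\begin{equation}\label{SG}
\begin{cases}
Lu+\sin(\beta u)=\kappa\xi, \qquad L=\dt^2+\eta\dt+1-\Delta,\\
(u,\dt u)|_{t=0}=(\phi_0,\phi_1).
\end{cases}
\end{equation}
Here $\beta>0$ and $\xi$ is a real space-time white noise. The initial data are independent of $\xi$ and are given by
\begin{equation}\label{data}
\phi_0=\frac{\sqrt a}{2\pi}\sum_{n\in\Z^2}\frac{g_n}{\jb n}e^{in\cdot x},
\qquad
\phi_1=\frac{\sqrt a}{2\pi}\sum_{n\in\Z^2}h_ne^{in\cdot x},
\end{equation}
where $\jb n=(1+|n|^2)^{1/2}$, $a\ge0$, and $g_n,h_n$ are standard complex Gaussians, independent up to $g_{-n}=\overline{g_n}$ and $h_{-n}=\overline{h_n}$. We treat two cases, each with its own \emph{temperature} $\theta(t)$:
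\begin{itemize}
\item[(H)] the heated case: $\eta=0$, $\kappa=1$, $a\ge0$, and $\theta(t)=a+\frac t2$;
\item[(G)] the Gibbs case: $\eta\in\{0,1\}$, $\kappa=\sqrt{2\eta}$, $a=1$, and $\theta(t)=1$.
\end{itemize}
Case (H) includes zero initial data, and case (G) includes the deterministic equation.

Let $\Psi$ solve $L\Psi=\kappa\xi$ with the data \eqref{data}. We write $\vec u=(u,\dt u)$ and $\HH^s=H^s\times H^{s-1}$, and we let $\mu_t$ be the law of $\vec\Psi(t)$. Since $\Psi(t)$ is not a function for $t>0$, the nonlinearity must be renormalized. Fix a smooth, radial, radially non-increasing $\chi$ with $\chi=1$ on the ball of radius $\frac12$ and $\chi=0$ outside the unit ball. For real $N\ge1$, let $\Pi_N$ be the Fourier multiplier with symbol $\chi(n/N)$, and set
\[
\sigma_N(t)=\E\big[(\Pi_N\Psi(t,x))^2\big]=\frac{\theta(t)}{2\pi}\log N+O(1),
\qquad \gamma_N(t)=e^{\frac{\beta^2}2\sigma_N(t)}.
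\]
The truncated renormalized equation is
\begin{equation}\label{SGN}
Lu_N+\gamma_N\Pi_N\sin(\beta\Pi_Nu_N)=\kappa\xi,\qquad \vec u_N(0)=(\phi_0,\phi_1).
\end{equation}
Its nonlinearity is bounded and Lipschitz, so $u_N$ is global. The problem is to pass to the limit $N\to\infty$. The main difficulty is the roughness of the imaginary Gaussian chaos $\lim_N\gamma_Ne^{i\beta\Pi_N\Psi(t)}$. Its regularity is just below $-\beta^2\theta(t)/4\pi$, and its variance diverges once $\beta^2\theta(t)\ge4\pi$.

Let us recall what is known. The parabolic model is locally well-posed for $\beta^2<8\pi$, by the work of Hairer and Shen \cite{HS} and of Chandra, Hairer, and Shen \cite{CHS}. The wave equation gains one derivative instead of two, and much less is understood. Oh, Robert, Sosoe, and Wang \cite{ORSW1} solved the undamped equation with deterministic data up to a small positive stopping time. In \cite{ORSW2}, they constructed invariant Gibbs dynamics for the damped equation when $\beta^2<2\pi$. Both arguments use product estimates at fixed time, which require $\beta^2\theta<2\pi$. This threshold was first crossed in \cite{OZ}, for the damped equation and for $\beta^2$ in a range ending below $2.1\pi$, by means of space-time estimates on the chaos and weighted bounds for cone multipliers. To our knowledge this is the best result to date. See \cite{BDL} for convergence to equilibrium when $\beta^2<2\pi$, and \cite{FZ} for the sinh-Gordon model.

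Our main result covers the entire range $\beta^2\theta<4\pi$. Assume $\beta^2a<4\pi$, and set
\[
T_*=\frac{8\pi}{\beta^2}-2a\quad\text{in case (H)},\qquad T_*=\infty\quad\text{in case (G)}.
\]

\begin{theorem}\label{THM:1}
There is a process $u$ on $[0,T_*)$ with the following properties for every $0<T<T_*$.

\smallskip\noindent
\textup{(i)} With probability $1$, $\vec u_N-\vec\Psi$ converges to $\vec u-\vec\Psi$ in $C([0,T];\HH^{1/2})$ as $N\to\infty$.

\smallskip\noindent
\textup{(ii)} The distributions $\gamma_N\sin(\beta\Pi_Nu)$ converge in probability on $(0,T)\times\T^2$. Their limit ${:}\sin(\beta u){:}$ satisfies $Lu+{:}\sin(\beta u){:}=\kappa\xi$.

\smallskip\noindent
\textup{(iii)} For $0\le t\le T$, the law of $\vec u(t)$ has a density with respect to $\mu_t$, and this density is bounded in $L^{4/3}(\mu_t)$ uniformly in $t$.
\end{theorem}

In particular, the undamped equation with zero data has a solution on the deterministic interval $[0,8\pi/\beta^2)$. For the Gibbs case, define
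\begin{equation}\label{V}
V_N(u)=\frac1\beta\int_{\T^2}\big(1-\gamma_N\cos(\beta\Pi_Nu)\big)dx .
\end{equation}
When $\theta=1$ and $\beta^2<4\pi$, $V_N$ converges in $L^2(\mu_0)$ to a limit $V$. The sine-Gordon Gibbs measure $\rho$ is the probability measure proportional to $e^{-V}\mu_0$; it is equivalent to $\mu_0$.

\begin{corollary}\label{COR:1}
Consider case \textup{(G)} with $0<\beta^2<4\pi$. For $\rho$-almost every initial datum, the solutions of \eqref{SGN} converge almost surely on every bounded time interval. The measure $\rho$ is invariant under the limiting dynamics.
\end{corollary}

\subsection{Outline of the proof}

Bourgain's argument \cite{Bo} uses an invariant measure to restart a local theory at many different times. Oh, Quastel, and Sosoe \cite{OQS} observed that invariance can be replaced by an \emph{evolution system of measures} \cite{DR}, that is, a family $\{\nu_t\}$ such that the dynamics transports $\nu_{t_1}$ to $\nu_{t_2}$. For the undamped stochastic KdV equation, their family is the white noise with variance $1+t$. This idea is our starting point. In our range of parameters there is no local theory to iterate, and we use the restarts to estimate the nonlinearity itself.

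\medskip\noindent
$\bullet$ \textbf{Distribution of the truncated solution.}
The natural candidate in case (H) is the Gibbs-type measure at the current temperature, $e^{-V_N/\theta(t)}\mu_t$. This family is an evolution system for \eqref{SGN} up to an explicit Feynman--Kac weight. The divergent terms in the weight cancel, which leads to the following bound.

\begin{proposition}\label{PROP:law}
Let $0<T<T_*$. There is $C>0$ such that
\[
\E\big[\varphi(\vec u_N(t))\big]\le C\|\varphi\|_{L^4(\mu_t)}
\]
for all $N\ge1$, $0\le t\le T$, and Borel functions $\varphi\ge0$.
\end{proposition}

\noindent
$\bullet$ \textbf{Restarting the linear flow.}
For $\ld\ge1$, let $\Pi_\ld^\sharp=\ld\partial_\ld\Pi_\ld$ and
\begin{equation}\label{Xi}
\Theta_\ld(u)=\gamma_\ld e^{i\beta\Pi_\ld u},\qquad
\Xi_\ld(u)=\ld\partial_\ld\Theta_\ld(u)=\Theta_\ld(u)\Big(i\beta\Pi^\sharp_\ld u+\frac{\beta^2}2\ld\partial_\ld\sigma_\ld\Big).
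\end{equation}
For the Gaussian process $\Psi$, integration in time gains up to half a derivative on $\Xi_\ld(\Psi)$. We need such a gain for $\Xi_\ld(u_N)$, although Proposition \ref{PROP:law} only describes $u_N$ at one time. We cut time into short intervals and replace $u_N$, on each of them, by the linear solution with the same data. Gaussian bounds apply to these linear solutions by Proposition \ref{PROP:law}. The error is controlled by the quantity $A$ that we are trying to bound. Optimizing the length of the intervals gives $A\les A^{1/2}$ with a random constant, and the estimate closes.

\medskip\noindent
$\bullet$ \textbf{Differentiation in the cutoff.}
We do not estimate the difference of two solutions. The derivative $\partial_Nu_N$ solves a linear wave equation whose potential and source depend on $u_N$ alone, and the previous step controls both. We show that $\partial_Nu_N$ is integrable in $N$.

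\begin{remark}
Several other ingredients have precedents. Lemma \ref{LEM:FK} is a form of Jarzynski's identity \cite{Jar}, and the argument that removes its weight follows Cruzeiro \cite{Cr}. Time-dependent Gibbs measures were used by Burq and Thomann \cite{BT}. Martingales in the scale parameter were applied to the sine-Gordon measure in \cite{LRV}. Bounding time integrals of a nonlinearity through one-time marginals is in the spirit of \cite{GJ}. Treating a dispersive equation as a Young equation goes back to \cite{CG}, and the induction on the cutoff in Section \ref{SEC:5} is related to \cite{Bri}. The idea of exploiting space-time smoothing of the chaos is due to \cite{OZ}.
\end{remark}

\begin{remark}
As in \cite{ORSW2}, the solution is constructed as the limit of the truncated dynamics. We do not prove uniqueness in a larger class, and we say nothing about $\beta^2\theta\ge4\pi$. When $a>0$, the Cameron--Martin theorem allows us to add any deterministic element of $\HH^1$ to the data in Theorem \ref{THM:1}\,(i). When $a=0$, we only treat zero data.
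\end{remark}

\section{Truncated dynamics and their distributions}\label{SEC:2}

For the rest of the paper, we fix $0<T<T_*$ and $0<\eps<\frac1{20}$ such that
\[
s_0:=\frac{\beta^2\theta(T)}{4\pi}<1-10\eps,\qquad\text{and we set}\quad r=\frac1\eps .
\]
Thus $\gamma_\ld(t)\les\ld^{s_0}$ on $[0,T]$. Implicit constants may depend on $\beta,a,T,\chi,\eps$, and the order of a moment. They never depend on $N$, $\ld$, or a frequency.

In case (G), we have $\mu_t=\mu_0$. In case (H), each real Fourier coordinate of $(\jb\nabla\Psi,\dt\Psi)$ at frequency $n$ has covariance matrix
\begin{equation}\label{Sigma}
\Sigma=\theta(t)\,\mathrm{Id}+\frac1{4\omega}
\begin{pmatrix}-\sin2\omega t&1-\cos2\omega t\\1-\cos2\omega t&\sin2\omega t\end{pmatrix},
\qquad\omega=\jb n .
\end{equation}
Its eigenvalues are $\theta(t)\pm|\sin\omega t|/2\omega$. In both cases, the explicit linear propagator gives
\begin{equation}\label{cov}
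\E\big[\widehat\Psi(n,t)\overline{\widehat\Psi(n,t')}\big]
=\theta(t')e^{-\frac\eta2(t-t')}\frac{\cos(|n|(t-t'))}{\jb n^2}+O(\jb n^{-3})
\end{equation}
for $0\le t'\le t\le T$, where Fourier coefficients are taken in an orthonormal basis.

The modes $|n|>N$ of $u_N$ coincide with those of $\Psi$ and are independent of the other modes. In this section we therefore restrict everything to the modes $|n|\le N$. Then \eqref{SGN} is a finite-dimensional SDE for $z=(u,\dot u)$, with nonlinear force $-F$, where
\[
F=\nabla_uV_N=\gamma_N\Pi_N\sin(\beta\Pi_Nu).
\]
Let $m_t$ be the density of $\mu_t$; it exists if $t>0$ or $a>0$. Set
\[
W_t=\frac{V_N}{\theta(t)},\qquad
\zeta=-\nabla_{\dot u}\log m_t-\frac{\dot u}{\theta(t)},\qquad
U=\Pi_Nu,\qquad Y=\theta(t)^2\,\Pi_N\zeta,
\]
and
\begin{equation}\label{G}
G_t=\frac{\theta'}{\theta^2}V_N+\frac{\gamma_N}{\theta^2}\int_{\T^2}\big(Y\sin\beta U-\beta\,\E_{\mu_t}[UY]\cos\beta U\big)dx .
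\end{equation}
In case (G), $\zeta=0$ and $G_t=0$.

\begin{lemma}\label{LEM:FK}
Let $0\le t_0\le t\le T$, with $t_0>0$ if $a=0$. Let $z$ solve the SDE from time $t_0$ with initial law $\mu_{t_0}$. Then, for every Borel function $\varphi\ge0$,
\begin{equation}\label{FK}
\E\Big[\varphi(z_t)\exp\Big(-W_{t_0}(z_{t_0})+\int_{t_0}^tG_\tau(z_\tau)d\tau\Big)\Big]=\int\varphi\,e^{-W_t}d\mu_t .
\end{equation}
\end{lemma}

\begin{proof}
The Fokker--Planck operator is $\mathcal A^*=\mathcal A_0^*+F\cdot\nabla_{\dot u}$, where $\mathcal A_0^*$ corresponds to the linear equation. We have $\dt m_t=\mathcal A_0^*m_t$, and the only $u$-derivative in $\mathcal A_0^*$ is $-\dot u\cdot\nabla_u$. Since $W_t$ depends only on $u$ and $\nabla_uW_t=F/\theta$,
\[
(\dt-\mathcal A^*)(e^{-W_t}m_t)=\big(-\dt W_t+F\cdot\zeta\big)e^{-W_t}m_t .
\]
By \eqref{V},
\[
-\dt W_t=\frac{\theta'}{\theta^2}V_N+\frac{\beta\sigma_N'}{2\theta}\gamma_N\int_{\T^2}\cos\beta U\,dx .
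\]
Integration by parts shows that $u$ and $\nabla_{\dot u}\log m_t$ are uncorrelated under $\mu_t$. Hence
\[
\E_{\mu_t}[U\,\Pi_N\zeta]=-\frac1\theta\E_{\mu_t}[\Pi_Nu\,\Pi_N\dot u]=-\frac{\sigma_N'}{2\theta},
\]
and therefore $-\dt W_t+F\cdot\zeta=G_t$.

It suffices to prove \eqref{FK} for $\varphi\in C_c^\infty$. The drift has bounded derivatives, the noise is additive, and $G$ and its derivatives grow at most linearly. Thus $\Phi_\tau(z)=\E_{\tau,z}[\varphi(z_t)\exp(\int_\tau^tG)]$ is smooth in $z$, has derivatives of size $O(e^{C|z|})$, and solves $(\partial_\tau+\mathcal A+G)\Phi=0$. As $m_\tau$ has Gaussian decay, we may integrate by parts and conclude that $\int\Phi_\tau e^{-W_\tau}m_\tau\,dz$ does not depend on $\tau$.
\end{proof}

\begin{lemma}\label{LEM:exp}
For every $c>0$, the integral $\int\exp\big(c|W_t|+c\sqrt t\,|G_t|\big)d\mu_t$ is bounded uniformly in $N\ge1$ and $0<t\le T$.
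\end{lemma}

\begin{proof}
We first claim that, under $\mu_t$,
\begin{equation}\label{var}
\Var\widehat U(n)+\Var\widehat Y(n)\les\frac{\theta^3}{1+\theta^2|n|^2}.
\end{equation}
This is clear in case (G). In case (H), write $\Sigma=\theta(\mathrm{Id}+B)$ in \eqref{Sigma}. Suppose that $a>0$ or $\omega t\ge1$. Then $\|B\|\le\min(1-c_0,\frac1{2\omega\theta})$ for some $c_0>0$, so $\Var\widehat\zeta(n)\les\theta^{-3}\omega^{-2}$ and $\Var\widehat u(n)\les\theta\omega^{-2}$. Suppose instead that $a=0$ and $\omega t<1$. Then $\Sigma_{11}\les\omega^2t^3$ and $\det\Sigma\sim\omega^2t^4$. Hence $\Var\widehat u(n)\les t^3$, and $\Var\widehat\zeta(n)\les\Sigma_{11}/\det\Sigma+t^{-1}\les t^{-1}$. This proves \eqref{var}.

Let $\mathsf M$ denote either $\beta V_N$ or $\theta^2G_t-\theta'V_N$. Since $t\les\theta(t)\les1$, it suffices to bound $\E\exp(c\theta^{-3/2}|\mathsf M|)$ for every $c$.

Split the frequencies into the shells $\{\theta|n|\le1\}$ and $\{2^{j-1}<\theta|n|\le2^j\}$, $j\ge1$. Realize $(U,Y)$ as the terminal value of a Gaussian martingale $(U_\tau,Y_\tau)$ in which the modes of the $j$th shell run as Brownian motions during $j\le\tau\le j+1$. By \eqref{var} and \eqref{cov}, the covariance operator of its increments has norm $\les\theta^34^{-\tau}d\tau$ on $L^2$, and
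\[
e^{\frac{\beta^2}2\E U_\tau(x)^2}\les2^{s_0\tau},\qquad
\E U_\tau(x)^2+\E Y_\tau(x)^2\les\theta(1+\tau).
\]
Define $\mathsf M_\tau$ by the formula for $\mathsf M$, with $(U_\tau,Y_\tau)$ and its own covariances in place of $(U,Y)$. These are Wick products, so $\mathsf M_\tau$ is a martingale with $\mathsf M_0=0$. Ito's formula gives
\[
\theta^{-3}\,d\jb{\mathsf M}_\tau\les4^{-(1-s_0)\tau}\big((1+\tau)^2+\|Y_\tau\|_{L^2}^2\big)d\tau .
\]
Consequently $\theta^{-3}(\jb{\mathsf M}_\infty-\jb{\mathsf M}_{\tau_0})\le C+\mathsf Q$, where $\mathsf Q\ge0$ is a Gaussian quadratic form with
\[
\E\mathsf Q\les\theta\int_{\tau_0}^\infty4^{-(1-s_0)\tau}(1+\tau)d\tau .
\]
If $2c^2\E\mathsf Q\le\frac14$, then $\E e^{2c^2\mathsf Q}\le2$. The inequality $\E e^{\pm cX_\infty}\le(\E e^{2c^2\jb X_\infty})^{1/2}$ for continuous martingales starting from $0$ then bounds $\E\exp(c\theta^{-3/2}|\mathsf M-\mathsf M_{\tau_0}|)$.

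If $\theta$ is below a threshold depending on $c$, we can take $\tau_0=0$. Otherwise we take $\tau_0=\tau_0(c)$ large. In that case $\theta^{-3/2}|\mathsf M_{\tau_0}|\le C_c(1+\|Y_{\tau_0}\|_{L^2})$, which has exponential moments of all orders.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PROP:law}]
Fix $t_0>0$ and let $z$ be as in Lemma \ref{LEM:FK}. Set
\[
\mathcal K=\E\exp\Big(W_{t_0}(z_{t_0})+\int_{t_0}^T|G_\tau(z_\tau)|d\tau\Big).
\]
This is finite, since $z$ is a Gaussian process plus a bounded one. By Cauchy--Schwarz, \eqref{FK}, and Lemma \ref{LEM:exp},
\begin{equation}\label{K}
\E\varphi(z_t)\le\mathcal K^{1/2}\Big(\int\varphi^2e^{-W_t}d\mu_t\Big)^{1/2}\les\mathcal K^{1/2}\|\varphi\|_{L^4(\mu_t)} .
\end{equation}
We use Cauchy--Schwarz again, followed by Jensen's inequality for the probability measure $d\tau/(2\sqrt{\tau T})$ on $[0,T]$. With Lemma \ref{LEM:exp} and \eqref{K}, we obtain
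\[
\mathcal K^2\les1+\sup_{t_0\le\tau\le T}\E\exp\big(4\sqrt{\tau T}\,|G_\tau(z_\tau)|\big)\les1+\mathcal K^{1/2}.
\]
Hence $\mathcal K\les1$, uniformly in $N$ and $t_0$.

The process $z$ is obtained from \eqref{SGN} by switching off the nonlinearity on $[0,t_0]$. For fixed $N$, it converges pathwise to the low modes of $\vec u_N$ as $t_0\to0$. Thus \eqref{K} passes to the limit for bounded continuous $\varphi$, and hence for all Borel $\varphi\ge0$. The high modes are restored by independence and Jensen's inequality.
\end{proof}

\section{Deterministic estimates}\label{SEC:3}

\subsection{Function spaces}

The letter $K$ always denotes a number in $\{1,2,4,\dots\}$. We set $P_1=\Pi_1$ and $P_K=\Pi_K-\Pi_{K/2}$. The kernels of $\Pi_\ld$, $\Pi_\ld^\sharp$, and $P_K$ are uniformly bounded in $L^1$.

We regard functions on $\T^2$ as periodic functions on $\R^2$. For $0<\delta\le T+1$, define
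\[
\|f\|_{(\delta)}=\sup_x\delta^{-1}\|f\|_{L^2(B(x,\delta))},\qquad
\|(f_0,f_1)\|_{E_\delta}=\|f_0\|_{(\delta)}+\|\nabla f_0\|_{(\delta)}+\|f_1\|_{(\delta)}.
\]
These norms are translation invariant, so the multipliers above are bounded on them and Bernstein's inequalities for derivatives hold. For $\delta'\le\delta$,
\[
\|f\|_{L^2}\les\|f\|_{(\delta)}\les\|f\|_{(\delta')}\les\|f\|_{L^\infty},
\]
and $\|f\|_{(T+1)}\sim\|f\|_{L^2}$. Covering a ball by squares of side $1/M$ and using Sobolev's embedding on each square, we get
\begin{equation}\label{prod}
\|fg\|_{(\delta)}\les\|f\|_{(1/M)}\sum_{|\alpha|\le2}M^{-|\alpha|}\|\nabla^\alpha g\|_{(\delta)},\qquad \delta\ge1/M .
\end{equation}
The energy inequality on a backward light cone gives
\begin{equation}\label{energy}
\|\vec H(t_1)\|_{E_\delta}\les\|\vec H(t_0)\|_{E_\delta}+\int_{t_0}^{t_1}\|LH(t)\|_{(\delta)}dt,\qquad0\le t_1-t_0\le\delta .
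\end{equation}

Given $I=[t_0,t_1]\subset[0,T]$, let $\I_If=\vec H(t_1)$, where $LH=f$ and $\vec H(t_0)=0$. If $I$ is partitioned into intervals $I_k$, then \eqref{energy} yields
\begin{equation}\label{add}
\|\I_If\|_{E_\delta}\les\sum_k\|\I_{I_k}f\|_{E_\delta},\qquad\delta\ge|I| .
\end{equation}
We measure cancellation in time by
\[
[f]_I=\sup_{I'\subset I}|I'|^{-1/2}\|\I_{I'}f\|_{E_{|I'|}},\qquad[f]=[f]_{[0,T]} .
\]
A \emph{dyadic interval} is one of the form $[k2^{-j}T,(k+1)2^{-j}T]\subset[0,T]$. Every interval is, up to a null set, a union of non-overlapping dyadic intervals, with at most two of each length. By \eqref{add}, restricting the supremum in $[f]_I$ to dyadic $I'$ changes it by at most a constant factor. By \eqref{energy},
\begin{equation}\label{triv}
\|\I_If\|_{E_{|I|}}\les|I|^{1-\eps}\|f\|_{L^r(I;L^\infty)} .
\end{equation}
Our norm for the nonlinearity is
\[
\|f\|_\Q=\sup_K\Big(K^{-1+\eps}\|\Pi_Kf\|_{L^r([0,T];L^\infty)}+K^{-\frac12+\eps}[\Pi_Kf]\Big).
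\]
Note that $\|f\|_\Q\les\|f\|_{L^\infty([0,T]\times\T^2)}$.

\subsection{Multiplication by a slowly varying function}

\begin{lemma}\label{LEM:slow}
Let $1/M\le|I|\le\delta$. Suppose that $\sup_{t\in I}\|\partial_{t,x}^\alpha g(t)\|_{(\delta)}\le BM^{|\alpha|}$ for $|\alpha|\le4$. Then
\[
\|\I_I(fg)\|_{E_\delta}\les B\,|I|\,M^{1/2}\,[f]_I .
\]
\end{lemma}

\begin{proof}
Cut $I$ into $O(|I|M)$ intervals of length between $\frac1{2M}$ and $\frac1M$. On one such interval $I'$, let $LH=f$ with zero data at the left endpoint. Throughout $I'$, we have $\|\vec H\|_{E_{1/M}}\les M^{-1/2}[f]_I$. Integrating $\dt H$ in time also gives $\|H\|_{(1/M)}\les M^{-3/2}[f]_I$.

The function $Hg$ has zero data, and
\[
fg=L(Hg)-2\dt H\dt g+2\nabla H\cdot\nabla g-H(\dt^2+\eta\dt-\Delta)g .
\]
By \eqref{prod}, the $E_\delta$-norm of $(Hg,\dt(Hg))$ is $\les BM^{-1/2}[f]_I$, and the last three terms have $(\delta)$-norm $\les BM^{1/2}[f]_I$. Hence \eqref{energy} gives $\|\I_{I'}(fg)\|_{E_\delta}\les BM^{-1/2}[f]_I$. We conclude by \eqref{add}.
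\end{proof}

\subsection{The linearized equation}

Set $b=\frac12+\eps(\frac12-\eps)>\frac12$.

\begin{lemma}\label{LEM:bil}
Let $f$ be real-valued and bounded, and let $L\psi=0$. For every interval $I\subset[0,T]$,
\begin{align}
\|P_K\I_If\|_{\HH^{1/2}}&\les K^{-\eps/2}|I|^b\|f\|_\Q,\label{src}\\
\|\I_I(f\psi)\|_{\HH^{1/2}}&\les|I|^b\|f\|_\Q\|\vec\psi(0)\|_{\HH^{1/2}} .\label{op}
\end{align}
\end{lemma}

\begin{proof}
Normalize $\|f\|_\Q=1$. By the definition of $\Q$ and \eqref{triv}, the left-hand side of \eqref{src} is bounded by a constant times each of
\begin{equation}\label{two}
K^{-\eps}|I|^{1/2}\qquad\text{and}\qquad K^{\frac12-\eps}|I|^{1-\eps}.
\end{equation}
The geometric mean with weights $1-\eps$ and $\eps$ is $K^{-\eps/2}|I|^b$. This proves \eqref{src}.

If $L\psi'=0$, then for any $H$,
\begin{equation}\label{dual}
\frac d{dt}\Big(e^{\eta t}\int_{\T^2}(\dt H\,\psi'-H\,\dt\psi')dx\Big)=e^{\eta t}\int_{\T^2}LH\,\psi'\,dx .
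\end{equation}
The pairing on the left identifies $\HH^{1/2}$ with its dual. So \eqref{op} follows once we show that
\[
\mathcal B(\psi,\psi')=\int_I\int_{\T^2}e^{\eta t}f\psi\psi'\,dx\,dt
\]
is $O(|I|^b)$ for two solutions whose data have $\HH^{1/2}$-norm at most $1$. The form $\mathcal B$ is symmetric, so it suffices to consider $\mathcal B(P_M\psi,P_K\psi')$ with dyadic $M\le K$. In this expression we may replace $f$ by $\Pi_{4K}f$.

H\"older's inequality gives the second bound in \eqref{two}. For the first, we apply Lemma \ref{LEM:slow} with $g=P_M\psi$, $\delta=T+1$, $B\sim M^{-1/2}$, and $\max(M,1/|I|)$ in place of $M$. This gives
\[
\|\I_I(\Pi_{4K}f\cdot P_M\psi)\|_{\HH^1}\les K^{\frac12-\eps}|I|^{1/2}.
\]
Since $\|P_K\vec\psi'\|_{\HH^0}\les K^{-1/2}$, the identity \eqref{dual} yields the first bound in \eqref{two}. Therefore $|\mathcal B(P_M\psi,P_K\psi')|\les K^{-\eps/2}|I|^b$, which is summable over $M\le K$.
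\end{proof}

\begin{lemma}\label{LEM:lin}
Let $f$ and $f'$ be real-valued and bounded. Suppose that $\|f\|_\Q\le R$ and $\|\I_If'\|_{\HH^{1/2}}\le B|I|^b$ for all $I\subset[0,T]$. Then the solution of
\[
Lw+\beta\Pi_N(f\,\Pi_Nw)=f',\qquad\vec w(0)=0,
\]
satisfies $\|\vec w\|_{C([0,T];\HH^{1/2})}\le C_RB$, where $C_R$ does not depend on $N$.
\end{lemma}

\begin{proof}
Let $S(t)$ be the linear flow of $L$ on $\HH^{1/2}$, and set $y(t)=S(-t)\vec w(t)$. Then $y$ is Lipschitz in time and solves $dy=dX\,y+dy_0$. By \eqref{op}, the operator-valued path $X$ has $b$-H\"older seminorm $\les R$. The path $y_0$ has $b$-H\"older seminorm $\les B$.

Since $2b>1$, Young's inequality \cite{Yo} applies. It gives
\[
\Big\|\int_{t_0}^{t_1}dX\,y-\big(X(t_1)-X(t_0)\big)y(t_0)\Big\|\les R\,|y|_{b}\,|t_1-t_0|^{2b},
\]
where $|y|_b$ is the H\"older seminorm on $[t_0,t_1]$. On an interval whose length $\ell$ satisfies $R\ell^b\ll1$, we deduce that $|y|_b\les R\|y(t_0)\|+B$. Iterating over such intervals proves the lemma.
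\end{proof}

\section{Probabilistic uniform bound on the nonlinearity}\label{SEC:4}

The goal of this section is the following estimate.

\begin{proposition}\label{PROP:main}
For every finite $p\ge1$ and all $1\le\ld\le N$,
\[
\big\|\|\Xi_\ld(u_N)\|_\Q\big\|_{L^p(\Omega)}\les\ld^{-\eps}.
\]
\end{proposition}

The Gaussian input is the next lemma, which we prove in Appendix \ref{SEC:A}.

\begin{lemma}\label{LEM:gauss}
Let $p<\infty$, $\ld\ge1$, and $0\le t\le T$. For deterministic $k$,
\begin{align}
\Big\|\int_{\T^2}\Xi_\ld(\Psi)(t)\,k\,dx\Big\|_{L^p(\Omega)}&\les\ld^{-10\eps}\|k\|_{L^2(\T^2)},\label{g1}\\
\Big\|\int_0^T\!\!\int_{\T^2}\Xi_\ld(\Psi)\,k\,dx\,dt\Big\|_{L^p(\Omega)}&\les\ld^{-\frac12-5\eps}\|k\|_{L^2([0,T]\times\T^2)} .\label{g2}
\end{align}
\end{lemma}

Given a dyadic interval $J=[t_0,t_1]$, let $\Psi^J$ solve $L\Psi^J=\kappa\xi$ on $J$ with $\vec\Psi^J(t_0)=\vec u_N(t_0)$. The noise on $J$ is independent of $\vec u_N(t_0)$. By Proposition \ref{PROP:law} and Jensen's inequality, any functional $\Phi$ of paths on $J$ therefore satisfies
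\begin{equation}\label{restart}
\|\Phi(\Psi^J)\|_{L^p(\Omega)}\les\|\Phi(\Psi|_J)\|_{L^{4p}(\Omega)} .
\end{equation}
We write $K_\ld=\min(K,\ld)$, and we allow $K=\infty$ with $\Pi_\infty=\mathrm{Id}$.

\begin{lemma}\label{LEM:Z}
Given $1\le\ld\le N$, let $Z_\ld\ge1$ be the smallest number such that
\begin{align}
\|\Pi_K\Xi_\ld(u_N)\|_{L^r([0,T];L^\infty)}&\le Z_\ld\ld^{-8\eps}K_\ld,\label{Z1}\\
\|\Pi_K\Xi_\ld(\Psi^J)\|_{L^r(J;L^\infty)}&\le Z_\ld\ld^{-8\eps}K_\ld,\label{Z2}\\
[\Pi_K\Xi_\ld(\Psi^J)]_J&\le Z_\ld\ld^{-\frac12-3\eps}K_\ld\label{Z3}
\end{align}
for all $K$ and all dyadic $J$ with $|J|\ge1/\ld$. Then every moment of $Z_\ld$ is bounded uniformly in $\ld$ and $N$.
\end{lemma}

\begin{proof}
By Proposition \ref{PROP:law} and \eqref{restart}, moment bounds for $\Psi$ transfer to $u_N$ at each fixed time, and to $\Psi^J$ on $J$.

From \eqref{Xi}, we have $\|\nabla^m\Xi_\ld(\Psi)(t,x)\|_{L^p(\Omega)}\les\ld^{1+m}$ for every $m$. Hence, for $K>\ld^{1+\eps}$, the moments of $P_K\Xi_\ld(\Psi)(t,x)$ are $O(K^{-10})$. By Bernstein's inequality and \eqref{triv}, the total contribution of these frequencies to the left-hand sides of \eqref{Z1}--\eqref{Z3} has moments of size $O(\ld^{-9})$. There are only $O(\ld)$ intervals $J$, so this contribution is acceptable.

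It remains to treat $K\le\ld^{1+\eps}$, for which $K\le\ld^\eps K_\ld$. The kernel of $\Pi_K$ has $L^2$-norm $O(K)$. By \eqref{g1},
\[
\|\Pi_K\Xi_\ld(\Psi)(t,x)\|_{L^p(\Omega)}\les\ld^{-9\eps}K_\ld .
\]
Next, let $J'\subset J$ be dyadic and write $\I_{J'}\Pi_Kf=(H_0,H_1)$. By Plancherel's theorem, each of $H_0(x)$, $\nabla H_0(x)$, and $H_1(x)$ is the integral of $f$ against a kernel of $L^2_{t,x}$-norm $O(K|J'|^{1/2})$. For $f=\Xi_\ld(\Psi)$, \eqref{g2} bounds their moments by $\ld^{-\frac12-4\eps}K_\ld|J'|^{1/2}$.

Passing to the supremum in $x$ costs a factor $K^{2/p}$ by Bernstein's inequality. Taking the maximum over $K$, $J$, and dyadic $J'$ with $|J'|\ge\ld^{-2}$ costs a factor $\ld^{C/p}$. For large $p$, the total loss is at most $\ld^\eps$. Finally, the intervals with $|J'|<\ld^{-2}$ are covered by \eqref{triv} and \eqref{Z2}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PROP:main}]
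The argument is now pathwise. Set
\[
A=1+\sup_KK^{-1/2}[\Pi_K\Theta_N(u_N)],
\]
which is finite because $\Theta_N(u_N)$ is bounded.

\medskip\noindent
$\bullet$ \textbf{Step 1: Regularity of the remainder.}
Let $J$ be dyadic with length $h\ge1/\ld$, and let $v=u_N-\Psi^J$ on $J$. Then $Lv=-\Pi_N\Im\Theta_N(u_N)$ with zero data. By the definition of $A$,
\[
\sup_{t\in J}\|\Pi_K\vec v(t)\|_{E_h}\les Ah^{1/2}K^{1/2}.
\]
Hence, on $J$,
\begin{equation}\label{v}
\|P_Kv\|_{(h)}\les Ah^{1/2}K^{-1/2},\qquad\|\Pi_\ld^\sharp v\|_{(h)}\les Ah^{1/2}\ld^{-1/2}.
\end{equation}
Extend $v$ to $t\in\R$ so that it is constant in time on each side of $J$, and let $g=e^{i\beta\Pi_\ld v}$. Splitting $v$ at frequency $(|\tau|+|y|)^{-1}$, and using that $s\mapsto e^{i\beta s}$ is Lipschitz, we obtain
\begin{equation}\label{mod}
\sup_{t\in\R}\|g(t+\tau,\cdot+y)-g(t,\cdot)\|_{(h)}\les Ah^{1/2}(|\tau|+|y|)^{1/2}.
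\end{equation}
Since $g=1$ at the left endpoint of $J$, this also gives $\sup_t\|g(t)-1\|_{(h)}\les Ah$.

Let $\phi_M$ be a smooth compactly supported approximate identity on $\R^3$ at scale $1/M$. For $M=2^j/h\le\ld$ with $j\ge0$, set
\[
g_{1/h}=\phi_{1/h}*(g-1),\qquad g_M=(\phi_M-\phi_{M/2})*g\quad(j\ge1).
\]
By \eqref{mod}, we have $g=1+\sum_Mg_M+g_*$ with
\begin{equation}\label{gM}
\sup_t\|\partial_{t,x}^\alpha g_M\|_{(h)}\les Ah^{1/2}M^{|\alpha|-\frac12},\qquad
\sup_t\|g_*\|_{(h)}\les Ah^{1/2}\ld^{-1/2}.
\end{equation}

\medskip\noindent
$\bullet$ \textbf{Step 2: One interval.}
Let $f=\Xi_\ld(\Psi^J)$. By \eqref{Xi},
\[
\Xi_\ld(u_N)=f+\sum_Mfg_M+fg_*+i\beta\,\Theta_\ld(u_N)\,\Pi_\ld^\sharp v\qquad\text{on }J.
\]
Lemma \ref{LEM:slow}, \eqref{gM}, and \eqref{Z3} with $K=\infty$ give
\[
\|\I_J(fg_M)\|_{E_h}\les Z_\ld A\ld^{\frac12-3\eps}h^{3/2},
\]
and there are $O(\log(2+\ld))$ values of $M$. The last two terms obey the same bound. To see this, use \eqref{energy} with \eqref{Z2}, \eqref{v}, \eqref{gM}, and the inequalities $h^{-\eps}\le\ld^\eps$ and $|\Theta_\ld|\les\ld^{1-10\eps}$. Applying \eqref{Z3} to the first term, we conclude that
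\begin{equation}\label{one}
\|\I_J\Pi_K\Xi_\ld(u_N)\|_{E_h}\les Z_\ld\ld^{-2\eps}\big(\ld^{-1/2}K_\ld h^{1/2}+A\ld^{1/2}h^{3/2}\big).
\end{equation}

\medskip\noindent
$\bullet$ \textbf{Step 3: Choice of the time step.}
We claim that
\begin{equation}\label{claim}
[\Pi_K\Xi_\ld(u_N)]\les Z_\ld\ld^{-2\eps}(AK_\ld)^{1/2}.
\end{equation}
Let $I$ be dyadic with length $\delta$, and set $h_*=K_\ld/(A\ld)$. Write $X=\delta^{-1/2}\|\I_I\Pi_K\Xi_\ld(u_N)\|_{E_\delta}$.

Suppose first that $\min(\delta,h_*)<2/\ld$. By \eqref{triv} and \eqref{Z1}, $X\les\delta^{\frac12-\eps}Z_\ld\ld^{-8\eps}K_\ld$. If $\delta<2/\ld$, this is $\les Z_\ld\ld^{-7\eps}K_\ld^{1/2}$. If $h_*<2/\ld$, then $K_\ld\les(AK_\ld)^{1/2}$. Either way, $X$ satisfies the bound in \eqref{claim}.

Suppose next that $2/\ld\le\delta\le h_*$. Then \eqref{one} with $J=I$ gives $X\les Z_\ld\ld^{-2\eps}\ld^{-1/2}K_\ld$, which is sufficient.

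Finally, suppose that $2/\ld\le h_*<\delta$. Cut $I$ into dyadic intervals of length $h\in(h_*/2,h_*]$. By \eqref{add} and \eqref{one},
\[
X\les\delta^{1/2}Z_\ld\ld^{-2\eps}\big(\ld^{-1/2}K_\ld h^{-1/2}+A\ld^{1/2}h^{1/2}\big)\les Z_\ld\ld^{-2\eps}(AK_\ld)^{1/2}.
\]
This proves \eqref{claim}.

\medskip\noindent
$\bullet$ \textbf{Step 4: Conclusion.}
We have $\Theta_N=\Theta_1+\int_1^N\Xi_\ld\frac{d\ld}\ld$ and $|\Theta_1|\les1$. Thus \eqref{claim} gives
\[
A\les1+A^{1/2}\int_1^NZ_\ld\ld^{-2\eps}\frac{d\ld}\ld .
\]
Since $A$ is finite, Lemma \ref{LEM:Z} shows that all its moments are bounded uniformly in $N$. Now $K_\ld\le K^{1-\eps}\ld^\eps$ and $K_\ld^{1/2}\le K^{\frac12-\eps}\ld^\eps$. Hence \eqref{Z1} and \eqref{claim} yield $\|\Xi_\ld(u_N)\|_\Q\les Z_\ld A^{1/2}\ld^{-\eps}$, and the proposition follows.
\end{proof}

Integrating in $\ld$, we obtain
\begin{equation}\label{tail}
\big\|\|\Theta_\Lambda(u_N)\|_\Q\big\|_{L^p(\Omega)}\les1,\qquad
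\big\|\|\Theta_N(u_N)-\Theta_\Lambda(u_N)\|_\Q\big\|_{L^p(\Omega)}\les\Lambda^{-\eps}
\end{equation}
for $1\le\Lambda\le N$.

\section{Approximation argument}\label{SEC:5}

\begin{proof}[Proof of Theorem \ref{THM:1}]
The function $u_N-\Psi$ solves a finite-dimensional ODE that depends smoothly on $N$. Set $w_N=\partial_Nu_N$ and $q_N=\Theta_N(u_N)$.

\medskip\noindent
$\bullet$ \textbf{Step 1: The derivative in $N$.}
We have
\begin{equation}\label{dq}
\partial_Nq_N=N^{-1}\Xi_N(u_N)+i\beta q_N\Pi_Nw_N .
\end{equation}
Differentiating \eqref{SGN} therefore gives
\[
Lw_N+\beta\Pi_N(\Re q_N\cdot\Pi_Nw_N)=-N^{-1}\Im\big(\Pi_N^\sharp q_N+\Pi_N\Xi_N(u_N)\big),\qquad\vec w_N(0)=0 .
\]
The term $\Pi_N^\sharp q_N$ is supported on frequencies $|n|\sim N$. By \eqref{src} and Lemma \ref{LEM:lin}, whenever $\|q_N\|_\Q\le R$ we have
\begin{equation}\label{w}
\|\vec w_N\|_{C([0,T];\HH^{1/2})}\le C_RD_N,\qquad
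D_N:=N^{-1}\big(N^{-\eps/2}+\|\Xi_N(u_N)\|_\Q\big).
\end{equation}
By Proposition \ref{PROP:main}, $\|D_N\|_{L^2(\Omega)}\les N^{-1-\eps/2}$. In particular, $\int_1^\infty D_N\,dN<\infty$ almost surely. Part (i) thus follows if we show that
\begin{equation}\label{goal}
\limsup_{N\to\infty}\|q_N\|_\Q<\infty\qquad\text{almost surely.}
\end{equation}

\medskip\noindent
$\bullet$ \textbf{Step 2: Proof of \eqref{goal}.}
Set
\[
\Lambda=N^{\eps/10},\qquad \widetilde q_N=\Theta_\Lambda(u_N),\qquad d_N=\|q_N-\widetilde q_N\|_\Q .
\]
By \eqref{tail}, every $L^p(\Omega)$-norm of $d_N$ is $O(N^{-\eps^2/10})$. Moreover,
\[
\partial_N\widetilde q_N=\frac\eps{10N}\Xi_\Lambda(u_N)+i\beta\widetilde q_N\Pi_\Lambda w_N,\qquad
\|\widetilde q_N\Pi_\Lambda w_N\|_{L^\infty_x}\les\Lambda^2\|w_N\|_{L^2_x}.
\]
Let $D_N'=N^{-1}\|\Xi_\Lambda(u_N)\|_\Q+\Lambda^2D_N$. Proposition \ref{PROP:main} gives $\|D_N'\|_{L^2(\Omega)}\les N^{-1-\eps^2/10}$. Whenever $\|q_N\|_\Q\le R$, the bounds \eqref{dq} and \eqref{w} imply
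\begin{equation}\label{der}
\|\partial_N\widetilde q_N\|_\Q\le C_RD_N',\qquad\|\partial_Nq_N\|_\Q\le C_RN^2D_N .
\end{equation}

Fix $R$ and $N_0$, and let $N_*=\inf\{N\ge N_0:\|q_N\|_\Q\ge R\}$. On the event $\{N_*<\infty\}$, we integrate \eqref{der} over $[N_0,N_*]$. For any integer $m\ge2$, this gives
\begin{align*}
R&\le\|\widetilde q_{N_0}\|_\Q+C_R\int_{N_0}^\infty D_N'\,dN+d_{N_*},\\
d_{N_*}^m&\le d_{N_0}^m+mC_R\int_{N_0}^\infty d_N^{m-1}\big(N^2D_N+D_N'\big)dN .
\end{align*}
Choose $m$ with $(m-1)\eps^2>30$. As $N_0\to\infty$, the integral in the first line and the right-hand side of the second line tend to $0$ in $L^1(\Omega)$. By \eqref{tail},
\[
\limsup_{N_0\to\infty}\PP(N_*<\infty)\le\sup_N\PP\big(\|\widetilde q_N\|_\Q\ge R/2\big)\les R^{-1}.
\]
Letting $R\to\infty$ proves \eqref{goal}, and hence (i). Since $T<T_*$ is arbitrary, the limit $u$ is defined on $[0,T_*)$.

\medskip\noindent
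$\bullet$ \textbf{Step 3: The limiting equation and its law.}
For fixed $\Lambda$, part (i) shows that $\Theta_\Lambda(u_N)\to\Theta_\Lambda(u)$ uniformly on $[0,T]\times\T^2$, almost surely. Together with \eqref{tail}, this implies that $q_N$ and $\Theta_\Lambda(u)$ are both Cauchy in probability in $L^r([0,T];H^{-1})$, and that they have the same limit $q$. Passing to the limit in \eqref{SGN} gives $Lu+\Im q=\kappa\xi$, which is (ii).

The bound in Proposition \ref{PROP:law} passes to the limit for bounded continuous $\varphi$. By duality, this gives (iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{COR:1}]
We have $V_N-V_{N'}=-\beta^{-1}\Re\int_{N'}^N\int_{\T^2}\Xi_\ld\,dx\,\frac{d\ld}\ld$, so \eqref{g1} shows that $V_N$ converges in $L^2(\mu_0)$. By Lemma \ref{LEM:exp}, $e^{-V_N}\to e^{-V}$ in $L^1(\mu_0)$. The first assertion is Theorem \ref{THM:1}\,(i), because $\rho$ is equivalent to $\mu_0$.

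Since $G=0$, Lemma \ref{LEM:FK} with $t_0=0$ gives
\[
\E\big[e^{-V_N(\phi_0)}\varphi(\vec u_N(t))\big]=\int\varphi\,e^{-V_N}d\mu_0 .
\]
Taking $\varphi$ bounded and continuous on $\HH^{-1}$ and letting $N\to\infty$ proves invariance.
\end{proof}

\appendix

\section{Space-time estimate on the imaginary chaos}\label{SEC:A}

The idea is to split $\Psi$ into independent scales and to extract up to four of them. Two are estimated in $L^2_x$, and the other two supply decay in time through dispersion.

\begin{proof}[Proof of Lemma \ref{LEM:gauss}]
We may assume $p\ge2$. For a centered Gaussian $X$, we write ${:}e^{i\beta X}{:}=e^{i\beta X+\frac{\beta^2}2\E X^2}$.

\medskip\noindent
$\bullet$ \textbf{Step 1: Independent scales.}
Choose $m\ge0$ with $2^m\le\ld<2^{m+1}$. If $m\ge1$, set
\[
\chi_0=\chi,\qquad\chi_j=\chi(2^{-j}\cdot)-\chi(2^{1-j}\cdot)\quad(1\le j<m),\qquad\chi_m=1-\chi(2^{1-m}\cdot).
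\]
If $m=0$, set $\chi_0=1$. These functions are non-negative and sum to $1$. In law, we may thus write $\Psi=\sum_{j\le m}\Psi_j$, where the $\Psi_j$ are independent and $\Psi_j$ is a copy of the image of $\Psi$ under the multiplier $\sqrt{\chi_j}$.

For $j<m$, we have $\Pi_\ld\Psi_j=\Psi_j$ and $\Pi_\ld^\sharp\Psi_j=0$. Therefore
\[
\Xi_\ld(\Psi)=\mathsf d\,\mathsf E_m,\qquad
\mathsf E_j=\prod_{\ell<j}\mathsf e_\ell,\qquad
\mathsf e_j={:}e^{i\beta\Psi_j}{:},\qquad
\mathsf d=\partial_\varsigma\big|_{\varsigma=0}{:}e^{i\beta(\Pi_\ld\Psi_m+\varsigma\Pi_\ld^\sharp\Psi_m)}{:}\,.
\]
By \eqref{cov}, the modulus of $\mathsf E_j$ is deterministic and satisfies $|\mathsf E_j|\les2^{s_0j}$.

For $j<m$, let $C_j(t,t',x-x')$ be the absolute value of the covariance of $\Psi_j$. Let $C_m$ be the sum of the absolute values of the four covariances formed from $\Pi_\ld\Psi_m$ and $\Pi^\sharp_\ld\Psi_m$. We claim that, for $0\le j\le m$,
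\begin{equation}\label{C}
\|C_j(t,t')\|_{L^2_x}\les2^{-j},\qquad
\|C_j(t,t')\|_{L^\infty_x}\les\jb{2^j(t-t')}^{-1/2},\qquad
\|C_m(t,t)\|_{L^1_x}\les4^{-m}.
\end{equation}
The first bound is Plancherel's theorem. The error term in \eqref{cov} contributes $O(2^{-j})$ in $L^\infty_x$ and $O(4^{-j})$ in $L^2_x$, which is acceptable in the other two bounds. For $j\ge1$, the main term in \eqref{cov} is $4^{-j}\cos(|n|(t-t'))$ times a smooth bump function adapted to $|n|\sim2^j$. At $t=t'$, this gives the third bound. By stationary phase, the corresponding kernel on $\R^2$ is bounded by
\[
C\jb{2^j(t-t')}^{-1/2}\jb{2^j(|x|-|t-t'|)}^{-10},
\]
and Poisson summation gives the second bound. The case $j=0$ is immediate.

\medskip\noindent
$\bullet$ \textbf{Step 2: A conditional estimate.}
Let $\mathcal S\subset\{0,\dots,m-1\}$ have at most three elements, and let $\ell\le\min(\mathcal S\cup\{m\})$. Consider
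\[
X=\iint k\,\mathsf E_\ell\,\mathsf d\prod_{j\in\mathcal S}(\mathsf e_j-1)\,dx\,dt .
\]
We condition on $\mathsf E_\ell$, which is independent of the other factors, and expand $X$ in Wiener chaoses. Multiplying the chaos of order $n$ by $(p-1)^{n/2}$ amounts to replacing $\beta$ by $\widetilde\beta=\beta\sqrt{p-1}$ in $\mathsf d$ and in the $\mathsf e_j$, $j\in\mathcal S$. By Nelson's hypercontractivity theorem \cite{Ne}, the conditional $L^p$-norm of $X$ is at most the conditional $L^2$-norm of this modified expression.

After the modification, the covariance of $\mathsf e_j-1$ is $\exp(\widetilde\beta^2\,\E[\Psi_j(t,x)\Psi_j(t',x')])-1=O(C_j)$. Similarly, the covariance of $\mathsf d$ is $O(C_m)$. By independence and Schur's test,
\begin{equation}\label{X}
\|X\|_{L^p(\Omega)}^2\les4^{s_0\ell}\|k\|_{L^2_{t,x}}^2\sup_t\iint C_m\prod_{j\in\mathcal S}C_j\,dx'\,dt' .
\end{equation}
The same argument at a fixed time, with $\mathcal S=\emptyset$ and the third bound in \eqref{C}, gives
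\begin{equation}\label{X0}
\Big\|\int_{\T^2}k\,\mathsf E_\ell\,\mathsf d\,dx\Big\|_{L^p(\Omega)}\les2^{s_0\ell-m}\|k\|_{L^2_x}.
\end{equation}
Taking $\ell=m$ proves \eqref{g1}.

\medskip\noindent
$\bullet$ \textbf{Step 3: Proof of \eqref{g2}.}
Let $s=1-10\eps$, so that $s>\max(s_0,\frac12)$, and let $\ell_0=\lfloor m/2\rfloor$. Telescoping gives
\begin{align*}
\mathsf E_m&=\mathsf E_{\ell_0}+\sum_{\ell_0\le j<m}(\mathsf e_j-1)\mathsf E_j,\\
\mathsf E_j&=1+\sum_{j'<j}(\mathsf e_{j'}-1)+\sum_{j''<j'<j}(\mathsf e_{j'}-1)(\mathsf e_{j''}-1)\mathsf E_{j''}.
\end{align*}
By \eqref{X0} and Minkowski's inequality, the term $\mathsf E_{\ell_0}$ contributes $O(\ld^{\frac s2-1}\|k\|_{L^2_{t,x}})$.

The other terms have the form considered in Step 2. By \eqref{C} and Cauchy--Schwarz in $x'$,
\[
\iint C_mC_j+\iint C_mC_jC_{j'}\les2^{-m-j},\qquad
\iint C_mC_jC_{j'}C_{j''}\les(1+j'')2^{-m-j-j''}.
\]
Hence, by \eqref{X}, the terms with a given $j$ contribute at most a constant times
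\[
2^{-\frac{m+j}2}\Big(1+j+\sum_{j''<j'<j}(1+j'')^{1/2}2^{(s_0-\frac12)j''}\Big)\|k\|_{L^2_{t,x}}\les2^{-\frac m2}2^{-(1-s)j}\|k\|_{L^2_{t,x}} .
\]
The sum over $j\ge\ell_0$ is again $O(\ld^{\frac s2-1}\|k\|_{L^2_{t,x}})$. Since $\frac s2-1=-\frac12-5\eps$, this proves \eqref{g2}.
\end{proof}

\end{document}
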